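# The complexity of an algebraic continued fraction is bounded or reaches $n\sqrt{\log n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p(n)$ be the block complexity of the sequence of partial quotients of a real algebraic number of degree at least three. We show that, for every $r\ge1$, the inequality $p(n)\le rn$ has solutions in only $O(r^2)$ dyadic intervals. Hence $p(n)\gg n\sqrt{\log n}$ outside a set of arbitrarily small upper logarithmic density. We also obtain a transcendence measure for automatic continued fractions whose exponent is polynomial in the degree. The main tool is a form of Roth's lemma in which the ratio of consecutive degrees does not grow with the number of variables.

## 1. Introduction and results

Every real algebraic number of degree at least three is expected to have unbounded partial quotients, but this has not been proved for any such number. A more accessible problem is to show that its partial quotients cannot follow a simple pattern.

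Let $\mathbf a=a_1a_2\ldots$ be an infinite word whose letters are positive integers. Let $p(n,\mathbf a)$ be the number of its distinct factors of length $n$; this is infinite when $\mathbf a$ is unbounded. Suppose that $[0;a_1,a_2,\ldots]$ is algebraic of degree at least three. Building on [1], Bugeaud [4] proved that
$$\lim_{n\to\infty}\frac{p(n,\mathbf a)}{n}=+\infty. \tag{1.1}$$
In Section 6 of [4] he suggested that
$$\limsup_{n\to\infty}\frac{p(n,\mathbf a)}{n(\log n)^{\eta}}=+\infty \tag{1.2}$$
for some $\eta>0$, in analogy with a theorem of Bugeaud and Evertse [5] on integer bases. Stephan recently established (1.2) for every $\eta<1/4$ in [14], and then for every $\eta<1/2$ in [15]. His argument does not reach the exponent $1/2$. Our first result does, and it applies to most values of $n$.

**Theorem 1.1.** *Let $\alpha=[0;a_1,a_2,\ldots]$ be algebraic of degree at least three. There is a constant $C_\alpha$ such that, for every real $r\ge1$,*
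$$\operatorname{Card}\{k\ge0:\ p(n,\mathbf a)\le rn\ \text{ for some } n\in[2^k,2^{k+1})\}\le C_\alpha r^2. \tag{1.3}$$
*Consequently, for every $c>0$, we have*
$$p(n,\mathbf a)\ge c\,n\sqrt{\log n}$$
*for all $n$ outside a set of upper logarithmic density at most $C_\alpha c^2$. In particular,*
$$\limsup_{n\to\infty}\frac{p(n,\mathbf a)}{n\sqrt{\log n}}>0 .$$

Inequality (1.3) contains both (1.1) and Theorem B of [15].

A word generated by a finite automaton satisfies $p(n,\mathbf a)=O(n)$, by a theorem of Cobham [6]. Thus (1.1) shows that an automatic continued fraction differs from every algebraic number of degree at least three. Our second result bounds the difference from below. The height of an algebraic number means the largest absolute value of the coefficients of its minimal polynomial over $\mathbf Z$.

**Theorem 1.2.** *Let $\xi=[0;a_1,a_2,\ldots]$, where $p(n,\mathbf a)=O(n)$; for example, $\mathbf a$ may be automatic. There is a constant $c=c(\xi)$ such that*
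$$|\xi-\alpha|\ge(3H)^{-D^{c}}$$
*for every algebraic number $\alpha$ of degree $D\ge3$ and height $H$.*

The measures of [3] have the exponent $\exp\big(c(\log 3D)^5(\log\log 3D)^4\big)$ in place of $D^c$.

Both theorems follow from a quantitative form of the combinatorial criterion of [4]. For a finite word $Z=z_1\ldots z_\ell$, let $|Z|=\ell$, let $\overline Z$ be its mirror image, and let $K(Z)$ be the denominator of $[0;z_1,\ldots,z_\ell]$. For the empty word we put $K=1$.

For $0<\varepsilon\le1$, let $\mathcal S(\mathbf a,\varepsilon)$ be the set of integers $k\ge0$ for which $\mathbf a$ has a prefix
$$Z=WUVU\qquad\text{or}\qquad Z=WUV\overline U$$
with
$$\log K(Z)\le 2^k,\qquad \log K(U)\ge\varepsilon\,2^k .$$
The words $W$ and $V$ may be empty. As in [4], we call the first type of prefix *stammering* and the second *quasi-palindromic*.

**Theorem 1.3.** *There is an effectively computable absolute constant $C$ with the following property. If $\alpha=[0;a_1,a_2,\ldots]$ is algebraic of degree $D\ge3$ and height $H$, then, for $0<\varepsilon\le1$,*
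$$\operatorname{Card}\mathcal S(\mathbf a,\varepsilon)\le C\varepsilon^{-2}\log D+\log_2\log(3H).$$

No assumption is made on the growth of the partial quotients. The hypotheses of Theorem 1.3 of [4] make $\mathcal S(\mathbf a,\varepsilon)$ infinite for some $\varepsilon$, so that criterion is included. The corresponding count in [15] treats stammering prefixes of a bounded word and is of order $\varepsilon^{-2}(1+\log\varepsilon^{-1})^2$.

The two logarithms in that count come from the Quantitative Subspace Theorem of Evertse and Ferretti [8]. We avoid them by running Schmidt's method directly, with two changes. First, we prove a Roth lemma in which the ratio of consecutive degrees is independent of the number $m$ of variables. Second, we keep track of the last successive minimum. This gives the auxiliary polynomial an index of order $m$ instead of $\varepsilon m$, which is large enough for that lemma.

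## 2. Auxiliary results

For a word $Z=z_1\ldots z_\ell$, put
$$M(Z)=\begin{pmatrix}z_1&1\\1&0\end{pmatrix}\cdots\begin{pmatrix}z_\ell&1\\1&0\end{pmatrix}.$$
Its upper left entry is $K(Z)$, and $M(\overline Z)=M(Z)^{\mathsf T}$. Therefore
$$K(\overline Z)=K(Z),\qquad K(YZ)\ge K(Y)K(Z). \tag{2.1}$$
If the letters of $Z$ are at most $A$, an induction gives
$$2^{(|Z|-1)/2}\le K(Z)\le(A+1)^{|Z|}. \tag{2.2}$$

We write $|\cdot|$ for the maximum norm of a vector. Let $\alpha=[0;a_1,a_2,\ldots]$ have convergents $p_\ell/q_\ell$, and set $\mathbf f_0=(1,0)$ and $\mathbf f_1=(\alpha,-1)$. If $Z=a_1\ldots a_\ell$, the rows of $M(Z)$ are $(q_\ell,q_{\ell-1})$ and $(p_\ell,p_{\ell-1})$. The classical bound $|q_j\alpha-p_j|\le q_{j+1}^{-1}$ then gives
$$|\mathbf f_0M(Z)|= K(Z),\qquad |\mathbf f_1M(Z)|\le K(Z)^{-1}. \tag{2.3}$$

For $\Lambda\in GL_4(\mathbf R)$, Minkowski's second theorem states that the successive minima of the norm $\mathbf x\mapsto|\Lambda\mathbf x|$ on $\mathbf Z^4$ satisfy
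$$|\det\Lambda|/24\le\lambda_1\lambda_2\lambda_3\lambda_4\le|\det\Lambda|. \tag{2.4}$$

We also need a version of Davenport's lemma (compare Chapter IV of [13]).

**Lemma 2.1.** *Let $\mathbf y_1,\ldots,\mathbf y_N$ be a basis of $\mathbf R^N$ with $|\mathbf y_j|\le\nu_j$, where $\nu_1\le\cdots\le\nu_N$. There are a permutation $\pi$ and vectors $\mathbf x_j\in\mathbf y_j+\sum_{i<j}\mathbf Z\mathbf y_i$ such that, for all $i$ and $j$, the coordinate $\pi(i)$ of $\mathbf x_j$ has absolute value at most $2^N\nu_{\min(i,j)}$.*

*Proof.* We use Gaussian elimination. At step $i$, let $\pi(i)$ be a coordinate at which the current $i$-th vector is largest in absolute value. Subtract real multiples of this vector from the later ones so that their coordinate $\pi(i)$ vanishes. Each step at most doubles their norms.

We obtain vectors $\mathbf z_j\in\mathbf y_j+\sum_{i<j}\mathbf R\mathbf y_i$ with $|\mathbf z_j|\le2^{j-1}\nu_j$, whose coordinates $\pi(1),\ldots,\pi(j-1)$ vanish. Choosing integers $n_{j-1},\ldots,n_1$ in this order, we can arrange that
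$$\mathbf x_j:=\mathbf y_j+\sum_{l<j}n_l\mathbf y_l=\mathbf z_j+\sum_{l<j}\theta_l\mathbf z_l,\qquad|\theta_l|\le1 .$$
Only the $\mathbf z_l$ with $l\le\min(i,j)$ contribute to the coordinate $\pi(i)$. ∎

The length $\|P\|$ of a polynomial is the sum of the absolute values of its coefficients. We write $h$ for the absolute logarithmic Weil height. Given positive integers $d_1,\ldots,d_m$, the *weight* of the divided derivative
$$\partial_{\mathbf i}=\prod_{j}\frac1{i_j!}\Big(\frac{\partial}{\partial X_j}\Big)^{i_j}$$
is $\sum_j i_j/d_j$. The *index* of a non-zero polynomial $P$ at a point, or along an irreducible variety, is the least weight of a derivative $\partial_{\mathbf i}P$ that does not vanish identically there.

**Theorem 2.2.** *Let $F_1,\ldots,F_s\in\overline{\mathbf Q}[X_1,\ldots,X_s]$ have degree at most $d_j$ in $X_j$. Let $\mathbf z\in(\overline{\mathbf Q}^{\times})^s$ be an isolated common zero, of multiplicity $\mu$.*

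(a) *We have $\mu\le s!\,d_1\cdots d_s$.*

(b) *Suppose that the coefficients are algebraic integers and that every Galois conjugate of every $F_i$ has length at most $e^{\ell}$. Then $\mu\,d_j\,h(z_j)\le s!\,d_1\cdots d_s\,\ell$ for each $j$.*

(c) *If $F_i$ has index $\tau_i$ at $\mathbf z$, then $\mu\ge\tau_1\cdots\tau_s\,d_1\cdots d_s$.*

*Proof.* Part (a) is the Bernstein–Kushnirenko bound for a box.

Part (b) is a case of its arithmetic analogue, due to Martínez and Sombra; see Theorem 1.1 of [12] and the inequality displayed after it. We apply it on $(\mathbf P^1)^s$, with the canonical height of the $j$-th coordinate. The roof functions of this height vanish, and its polytope is a unit segment. Each of the $s$ mixed volumes in the bound is therefore at most $(s-1)!\prod_{i\ne j}d_i$.

For (c), put $d=d_1\cdots d_s$ and substitute $X_j=z_j+Y_j^{d/d_j}$. The multiplicity becomes $\mu\prod_j(d/d_j)$, and $F_i$ now vanishes to order $d\tau_i$ at the origin. The multiplicity of an isolated intersection is at least the product of these orders ([11], Corollary 12.4). ∎

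## 3. A Roth lemma with bounded ratios

**Theorem 3.1.** *Let $\omega\ge1$, and let $d_1,\ldots,d_m$ be positive integers with $d_j\ge\omega d_{j+1}$ for $j<m$. Let $P\in\mathbf Z[X_1,\ldots,X_m]$ be non-zero, of degree at most $d_j$ in $X_j$. Let $\beta\in\mathbf Q^m$ satisfy*
$$d_j\,h(\beta_j)\ge\omega^m\big(\log\|P\|+d_1+\cdots+d_m\big),\qquad 1\le j\le m. \tag{3.1}$$
*Then the index of $P$ at $\beta$ is at most $m/\omega$.*

For the same conclusion with $\omega$ fixed, Evertse's version [7] requires ratios $d_j/d_{j+1}$ that grow like a power of $m$, and a factor $\exp(cm\log m)$ in (3.1). As in Faltings' Product Theorem [9] and in [7], we intersect derivatives of $P$ and compare a multiplicity with Bézout's bound. The gain comes from an induction on the codimension $s$. It gives the $s$ equations indices exceeding $s/\omega,\ldots,1/\omega$, and the product of these cancels the factor $s!$ in that bound.

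*Proof.* Put $\ell=\log\|P\|+d_1+\cdots+d_m$. We prove the following assertion by induction on $s$.

> *Along every irreducible subvariety of $\overline{\mathbf Q}^{\,m}$ of codimension $s$ through $\beta$, the index of $P$ is at most $s/\omega$.*

The case $s=0$ holds because $P\ne0$, and the case $s=m$ is the theorem. Assume the assertion in codimensions below $s$. Suppose that $\mathcal Z\ni\beta$ is irreducible of codimension $s$ and that $P$ has index greater than $s/\omega$ along $\mathcal Z$.

We construct polynomials $Q_1,\ldots,Q_s$ with two properties.

- $Q_i$ is a linear combination of the derivatives of $P$ of weight at most $(i-1)/\omega$, with roots of unity as coefficients.
- Every component through $\beta$ of $\{Q_1=\cdots=Q_i=0\}$ has codimension $i$.

Suppose that $Q_1,\ldots,Q_{i-1}$ have been chosen. By the induction hypothesis, on each component through $\beta$ of their zero set, some derivative of weight at most $(i-1)/\omega$ is not identically zero. The coefficients of $Q_i$ thus need only avoid finitely many proper linear subspaces. This is possible, since tuples of roots of unity are Zariski dense.

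Every conjugate of $Q_i$ has length at most $2^{d_1+\cdots+d_m}\|P\|\le e^\ell$. Moreover, $Q_i$ has index greater than $(s-i+1)/\omega$ at every point of $\mathcal Z$. In particular, $\mathcal Z$ is a component of the scheme $Q_1=\cdots=Q_s=0$. Let $\mu$ be its multiplicity.

Call $I\subset\{1,\ldots,m\}$ a *basis* if $(X_j)_{j\in I}$ is a transcendence basis of the function field of $\mathcal Z$. The projection of $\mathcal Z$ to these coordinates is dominant and generically étale. Hence, for $\mathbf z$ in a dense open subset of $\mathcal Z$, the substitution $X_j=z_j$ for $j\in I$ yields $s$ equations in $s$ unknowns having $(z_j)_{j\notin I}$ as an isolated zero of multiplicity $\mu$. No $\beta_j$ is zero, by (3.1), so we may also require that no $z_j$ is zero. The substitution does not lower the indices. Parts (c) and (a) of Theorem 2.2 give
$$s!\,\omega^{-s}\prod_{j\notin I}d_j<\mu\le s!\prod_{j\notin I}d_j\qquad\text{for every basis } I. \tag{3.2}$$

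• *First case: some coordinate $X_j$ is constant on $\mathcal Z$.*

Its value is $\beta_j$, and $j$ belongs to no basis. Fix a basis $I$. By Zariski density, we can choose $\mathbf z$ as above so that $z_i$ is a root of unity for every $i\in I$. The specialized equations have algebraic integer coefficients, and their conjugates have length at most $e^\ell$. Theorem 2.2(b) and the lower bound in (3.2) give $d_jh(\beta_j)<\omega^s\ell$. This contradicts (3.1).

• *Second case: no coordinate is constant on $\mathcal Z$.*

Let $\rho[a,b]$ be the transcendence degree of $X_a,\ldots,X_b$ on $\mathcal Z$, with the value $0$ for an empty range. Consider the two bases
$$I=\{j:\rho[1,j]>\rho[1,j-1]\},\qquad I'=\{j:\rho[j,m]>\rho[j+1,m]\}.$$
For $1\le k<m$, put
$$w_k=\operatorname{Card}(I\cap[1,k])-\operatorname{Card}(I'\cap[1,k])=\rho[1,k]+\rho[k+1,m]-\rho[1,m].$$
Then $w_k\ge0$. If $k+1\notin I$, the submodularity of the transcendence degree gives
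$$w_k=\rho[1,k+1]+\rho[k+1,m]-\rho[1,m]\ge\rho[k+1,k+1]=1 .$$
Exactly $s$ indices lie outside $I$, and $1\in I$. Thus $\sum_k w_k\ge s$, and summation by parts yields
$$\frac{\prod_{j\in I}d_j}{\prod_{j\in I'}d_j}=\prod_{k=1}^{m-1}\Big(\frac{d_k}{d_{k+1}}\Big)^{w_k}\ge\omega^s .$$
However, the lower bound in (3.2) for $I'$ and the upper bound for $I$ show that this quotient is less than $\omega^s$. This contradiction completes the induction. ∎

We pass from points to hyperplanes by Schmidt's specialization argument ([13], Chapter VI). For a linear form $\phi$, let $|\phi|$ be the largest absolute value of its coefficients.

**Corollary 3.2.** *Let $\omega,d_1,\ldots,d_m$ be as in Theorem 3.1. Let $P$ be a non-zero integer polynomial in $m$ blocks $\mathbf X_1,\ldots,\mathbf X_m$ of $N\ge2$ variables, homogeneous of degree $d_j$ in $\mathbf X_j$. Let $\phi_1,\ldots,\phi_m$ be linear forms, each with coprime integer coefficients, such that*
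$$d_j\log|\phi_j|\ge N\omega^m\big(\log\|P\|+d_1+\cdots+d_m\big),\qquad1\le j\le m .$$
*Then $P$ does not belong to the ideal of $\mathbf Q[\mathbf X_1,\ldots,\mathbf X_m]$ generated by the products $\prod_j\phi_j(\mathbf X_j)^{i_j}$ with $\sum_j i_j/d_j>m/\omega$.*

*Proof.* Write $\phi_j=\sum_i n_{ji}X_{ji}$, numbered so that $|n_{j1}|=|\phi_j|$. The integers $|n_{j1}|/\gcd(n_{j1},n_{ji})$, for $2\le i\le N$, have least common multiple $|n_{j1}|$. After a further renumbering, $\beta_j=-n_{j2}/n_{j1}$ therefore satisfies $h(\beta_j)\ge N^{-1}\log|\phi_j|$.

Suppose that $P$ lies in the ideal. In the coordinates $\phi_j,X_{j2},\ldots,X_{jN}$, this ideal is generated by monomials in the $\phi_j$ alone. Take a variable $X_{ji}$ with $i\ge3$, divide $P$ by the largest possible power of it, and then set it equal to zero. The result is non-zero and lies in the ideal attached to the restricted forms.

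Repeat this for all variables with $i\ge3$, and finally set every $X_{j2}$ equal to $1$. By homogeneity, we obtain a non-zero integer polynomial in $X_{11},\ldots,X_{m1}$. Its length is at most $\|P\|$ and its index at $\beta$ exceeds $m/\omega$. This contradicts Theorem 3.1. ∎

## 4. Quantitative criterion for stammering and quasi-palindromic continued fractions

We now prove Theorem 1.3. Let $\alpha$, $D$ and $H$ be as in its statement, and put $B=\log(3H)$. In this section, the constants $C_1,C_2,C_3$ and all implied constants are absolute and effectively computable.

Identify $\mathbf R^4$ with the space of $2\times2$ matrices $X$. We use the linear forms of [4]:
$$\begin{aligned}
L_1&=\mathbf f_0X\mathbf f_0^{\mathsf T}=X_{11},& L_2&=\mathbf f_0X\mathbf f_1^{\mathsf T}=\alpha X_{11}-X_{12},\\
L_3&=\mathbf f_1X\mathbf f_0^{\mathsf T}=\alpha X_{11}-X_{21},\quad& L_4&=\mathbf f_1X\mathbf f_1^{\mathsf T}=\alpha^2X_{11}-\alpha(X_{12}+X_{21})+X_{22}.
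\end{aligned}$$
Their matrix is its own inverse.

For $q\in\{1,2,3\}$, put $N=\binom4q$ and identify $\bigwedge^q\mathbf Z^4$ with $\mathbf Z^N$. The $q$-element subsets $I$ of $\{1,2,3,4\}$ give $N$ linear forms $L_I=\bigwedge_{i\in I}L_i$ on $\mathbf R^N$. Their matrix is again its own inverse. Its entries are integer polynomials in $\alpha$ of degree at most $6$ and of bounded length.

**Definition.** A real number $t\ge 1$ is *$(q,\Gamma)$-exceptional* if there are real numbers $b_I$ and linearly independent points $\mathbf x_1,\ldots,\mathbf x_N\in\mathbf Z^N$ such that:

(i) $|b_I|\le13t$ for all $I$, and $\sum_I b_I\le-\Gamma/2$;

(ii) for all $I$, we have $|L_I(\mathbf x_i)|\le e^{b_I}$ when $i<N$, and $|L_I(\mathbf x_N)|\le e^{b_I+\Gamma}$;

(iii) a linear form $\phi$ with coprime integer coefficients that vanishes at $\mathbf x_1,\ldots,\mathbf x_{N-1}$ satisfies $\log|\phi|\ge\Gamma/(2D)$.

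We first show that large elements of $\mathcal S(\mathbf a,\varepsilon)$ give exceptional numbers, and then that exceptional numbers are rare. The integer matrices in the next proof are essentially those of [2, 4]. The passage to an exterior power follows Schmidt [13].

**Proposition 4.1.** *Let $k\in\mathcal S(\mathbf a,\varepsilon)$ and $t=2^k$. If $\varepsilon t\ge C_1DB$, then $t$ is $(q,\Gamma)$-exceptional for some $q$ and some $\Gamma$ with $\varepsilon t/5\le\Gamma\le2t$.*

*Proof.* Let $Z,U,V,W$ be words attached to $k$. Put $Y=WUV$ in the stammering case and $Y=Z$ in the quasi-palindromic case. Set
$$u=\log K(U),\qquad x=\log K(W),\qquad y=\log K(Y).$$
By (2.1), we have $\varepsilon t\le u\le t/2$ and $x+u\le y\le t$. In the quasi-palindromic case we even have $x+2u\le y$. We take $C_1$ large, so that $u$ is large.

Start from the vector
$$\mathbf c^0=(x+y,\ x-y,\ y-x,\ -x-y).$$
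Define $\mathbf c$ by subtracting $2u$ from the fourth entry in the stammering case, and from the third entry in the quasi-palindromic case. In both cases, $|c_i|\le 3t$ and
$$c_4\le c_2\le-u,\qquad 0\le c_3\le c_1,\qquad c_3+c_4\le-2u,\qquad\sum_i c_i=-2u. \tag{4.1}$$
Write $c_I=\sum_{i\in I}c_i$. Let $\lambda_1\le\cdots\le\lambda_4$ be the successive minima on $\mathbf Z^4$ of the norm $\max_i e^{-c_i}|L_i(X)|$. Let $\mathbf g_1,\ldots,\mathbf g_4$ be linearly independent integer points at which they are attained.

*Step 1: a gap between two minima.* Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. In the stammering case, consider
$$X=M(W)\,J\,M(Y)^{\mathsf T}=\pm M(WU)\,J\,M(Z)^{\mathsf T}.$$
In the quasi-palindromic case, consider
$$X=M(W)M(Y)^{\mathsf T}=M(WU)M(WUV)^{\mathsf T}.$$
By (2.3), the first expression for $X$ gives $|L_i(X)|\le2e^{c_i^0}$ for all $i$. By (2.1) and (2.3), the second expression improves this by a factor $e^{-2u}$, for $i=4$ and $i=3$ respectively. Hence $\lambda_1\le2$.

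Now let $R$ run through the four matrices with one entry $1$ and three entries $0$. The integer matrices $M(W)RM(Y)^{\mathsf T}$ are linearly independent and satisfy $|L_i|\le e^{c_i^0}$ for all $i$. By (2.4), the minima of the norm attached to $\mathbf c^0$ therefore lie in $[1/24,1]$. Comparing the two norms and using (2.4) again, we get
$$\frac1{24}\le\lambda_1\le2,\qquad\lambda_4\le e^{2u},\qquad\frac{e^{2u}}{24}\le\lambda_1\lambda_2\lambda_3\lambda_4\le e^{2u}. \tag{4.2}$$
It follows that $\log(\lambda_4/\lambda_1)\ge2u/3-O(1)$. So there is $s\in\{1,2,3\}$ such that
$$\Gamma:=\log(\lambda_{s+1}/\lambda_s)\qquad\text{satisfies}\qquad u/5\le\Gamma\le2t .$$

*Step 2: the subspace below the gap has large height.* Let $E$ be the real span of $\mathbf g_1,\ldots,\mathbf g_s$.

**Claim.** *There is a set $I$ of $s$ indices such that the forms $L_i$, $i\in I$, are linearly independent on $E$, and $c_I\le-su/2$.*

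*Proof of the Claim.* Since $1,\alpha,\alpha^2$ are linearly independent over $\mathbf Q$, every rational zero of $L_4$ is a multiple of $J$. The common kernel of $L_2,L_3,L_4$ is spanned by
$$X_\alpha=\begin{pmatrix}1&\alpha\\ \alpha&\alpha^2\end{pmatrix}.$$
For the same reason, the smallest rational subspace containing $X_\alpha$ is the three-dimensional space of symmetric matrices.

If $s=1$, we can take $I=\{4\}$ or $I=\{2\}$, because $L_2(J)\ne0$.

If $s=2$, then $L_4$ is not identically zero on $E$, and $X_\alpha\notin E$. We can thus take $I=\{2,4\}$ or $I=\{3,4\}$.

If $s=3$ and $X_\alpha\notin E$, we take $I=\{2,3,4\}$. If $s=3$ and $X_\alpha\in E$, then $E$ is the space of symmetric matrices, and we take $I=\{1,2,4\}$.

By (4.1), we have $c_I\le-u$ when $s=1$, and $c_I\le-2u$ otherwise. ∎

Let $\mathbf G$ be a primitive integer vector proportional to $\mathbf g_1\wedge\cdots\wedge\mathbf g_s$. By (4.2),
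$$\sum_{i\le s}\log\lambda_i=\frac s4\sum_{i=1}^4\log\lambda_i-\frac14\sum_{i\le s<j}\log\frac{\lambda_j}{\lambda_i}\le\frac{su}2-\frac{3\Gamma}4 .$$
With $I$ as in the Claim, we deduce that
$$0<|L_I(\mathbf G)|\le6\,\lambda_1\cdots\lambda_s\,e^{c_I}\le6e^{-3\Gamma/4}.$$
On the other hand, $L_I(\mathbf G)=F(\alpha)$ for an integer polynomial $F$ of degree at most $6$ with $\|F\|\ll|\mathbf G|$. Liouville's inequality gives
$$|F(\alpha)|\ge\|F\|^{-D}\big((D+1)H\big)^{-6}.$$
Thus $3\Gamma/4\le D\log|\mathbf G|+O(DB)$. Since $\Gamma\ge C_1DB/5$, we obtain
$$\log|\mathbf G|\ge\Gamma/(2D). \tag{4.3}$$

*Step 3: the exterior power.* Put $q=4-s$. For $q$-element sets $I$ and $I'$, the point $\mathbf g_{I'}=\bigwedge_{i\in I'}\mathbf g_i$ satisfies
$$|L_I(\mathbf g_{I'})|\le6e^{c_I}\prod_{i\in I'}\lambda_i .$$
Order these points so that the products $\prod_{i\in I'}\lambda_i$ form a sequence $\nu_1\le\cdots\le\nu_N$. The last point corresponds to $I'=\{s+1,\ldots,4\}$, and $\nu_N/\nu_{N-1}=e^\Gamma$. By (4.1) and (4.2),
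$$\sum_I c_I+\sum_i\log\nu_i=\binom3{q-1}\Big(-2u+\sum_{i=1}^4\log\lambda_i\Big)\le0 .$$

Apply Lemma 2.1 in the coordinates $e^{-c_I}L_I/6$. We get linearly independent integer points $\mathbf x_1,\ldots,\mathbf x_N$ and an ordering $I_1,\ldots,I_N$ of the sets $I$ such that
$$|L_{I_i}(\mathbf x_j)|\le6\cdot2^Ne^{c_{I_i}}\nu_{\min(i,j)} .$$
Define
$$b_{I_i}=c_{I_i}+\log\nu_{\min(i,N-1)}+\log(6\cdot2^N).$$
Then (ii) holds. We also have $|b_I|\le12t+O(1)$ and $\sum_I b_I\le-\Gamma+O(1)$, which gives (i).

Finally, $\mathbf x_1,\ldots,\mathbf x_{N-1}$ span the same hyperplane as the points $\mathbf g_{I'}$ with $I'\ne\{s+1,\ldots,4\}$. This hyperplane has the equation $\mathbf G\wedge\mathbf x=0$. Hence $|\phi|=|\mathbf G|$, and (iii) follows from (4.3). ∎

In the next proof we use the auxiliary polynomial of Faltings and Wüstholz [10], in the manner of [8]. As in [15], the weights may vary from one block of variables to another.

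**Proposition 4.2.** *Fix $q\in\{1,2,3\}$ and $0<\delta\le2$, and put*
$$m=m(\delta)=\lceil2\cdot10^5\,\delta^{-2}\log(2D)\rceil .$$
*At most $7m$ powers of two $t\ge2^{C_2m}B$ are $(q,\Gamma)$-exceptional for some $\Gamma\in[\delta t,2\delta t]$.*

*Proof.* Suppose the contrary, and put $\omega=2^7$. We can select $m$ of these powers, $t_1,\ldots,t_m$, with $t_{j+1}\ge\omega t_j$. Let $\Gamma_j$, $b_{jI}$, $\mathbf x_{ji}$ and $\phi_j$ be the data attached to $t_j$. Set
$$T=t_m,\qquad d_j=T/t_j .$$
The $d_j$ are positive integers with $d_j\ge\omega d_{j+1}$ and $d_1+\cdots+d_m\le2d_1$.

Consider the polynomials in $m$ blocks $\mathbf X_j$ of $N$ variables that are homogeneous of degree $d_j$ in $\mathbf X_j$. Over $\mathbf R$, they have a basis consisting of the products
$$\prod_{j,I}L_I(\mathbf X_j)^{n_{jI}},\qquad\sum_I n_{jI}=d_j .$$
Call such a product *bad* if
$$\sum_{j,I}n_{jI}b_{jI}>-m\delta T/24 .$$

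Choose a product uniformly at random. The $m$ sums $\sum_I n_{jI}b_{jI}$ are independent and lie in $[-13T,13T]$. By symmetry and (i), the $j$-th sum has mean
$$\frac{d_j}N\sum_I b_{jI}\le-\frac{\delta T}{12}.$$
By Hoeffding's inequality, the proportion of bad products is at most
$$\exp\Big(-\frac{2(m\delta T/24)^2}{m(26T)^2}\Big)\le\exp\Big(-\frac{m\delta^2}{2\cdot10^5}\Big)\le\frac1{2D}.$$

We seek an integer polynomial $P$ whose expansion in this basis contains no bad product. The coefficient of a given product is a linear form in the coefficients of $P$. The coefficients of this linear form are integer polynomials in $\alpha$ of degree at most $12d_1$ and length $e^{O(d_1)}$. Reduce them modulo the minimal polynomial of $\alpha$ and clear denominators. Each bad product then gives $D$ linear equations with integer coefficients of size $e^{O(Bd_1)}$.

There are at most $N^{2d_1}$ unknowns, and at most half as many equations as unknowns. Siegel's lemma provides a solution $P\ne0$ with
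$$\log\|P\|\ll Bd_1 . \tag{4.4}$$
Since $0<\alpha<1$, the coefficients of $P$ in the above basis also have absolute values summing to at most $e^{O(Bd_1)}$.

Now substitute $\mathbf X_j=\sum_i Y_{ji}\mathbf x_{ji}$. The result is an integer polynomial in the $Y_{ji}$. By (ii), the coefficients of $L_I(\mathbf X_j)$ are bounded in absolute value by those of
$$e^{b_{jI}}\big(Y_{j1}+\cdots+Y_{j,N-1}+e^{\Gamma_j}Y_{jN}\big).$$
Consider a monomial of degree $i_j$ in $Y_{jN}$ for each $j$, where $\sum_j i_j/d_j\le m/\omega$. Then
$$\sum_j i_j\Gamma_j\le2\delta T\sum_j\frac{i_j}{d_j}\le\frac{m\delta T}{64}.$$
The coefficient of this monomial therefore has absolute value at most
$$\exp\Big(O(Bd_1)-\frac{m\delta T}{24}+\frac{m\delta T}{64}\Big).$$
We have $m\delta\ge1$ and $T/d_1=t_1\ge2^{C_2m}B$. So, for $C_2$ large, this bound is less than $1$, and the coefficient is zero. Since $Y_{jN}$ is a non-zero rational multiple of $\phi_j(\mathbf X_j)$, the polynomial $P$ belongs to the ideal described in Corollary 3.2.

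On the other hand, (iii) and the inequality $2D/\delta\le2^m$ give
$$d_j\log|\phi_j|\ge\frac{\delta T}{2D}\ge2^{(C_2-1)m}Bd_1 .$$
By (4.4), the hypothesis of Corollary 3.2 holds when $C_2$ is large enough. This is a contradiction. ∎

*Proof of Theorem 1.3.* Choose $C_3$ so that, for all $D\ge3$ and $0<\varepsilon\le1$,
$$2^{C_3\varepsilon^{-2}\log D}\ge\max\big\{C_1D/\varepsilon,\ 2^{C_2m(\varepsilon/5)}\big\}.$$
Discard the integers $k\ge0$ with $2^k<2^{C_3\varepsilon^{-2}\log D}B$. Their number is at most
$$C_3\varepsilon^{-2}\log D+\log_2B+1 .$$

Proposition 4.1 applies to every remaining $k\in\mathcal S(\mathbf a,\varepsilon)$. The resulting ratio $\Gamma/2^k$ lies in $[\delta_i,2\delta_i]$ for some $i\ge0$, where $\delta_i=2^i\varepsilon/5\le2$. There are three possible values of $q$. By Proposition 4.2, the number of remaining $k$ is at most
$$\sum_{i\ge0,\ \delta_i\le2}21\,m(\delta_i)\ll\sum_{i\ge0}4^{-i}\varepsilon^{-2}\log D\ll\varepsilon^{-2}\log D .$$
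This proves the theorem. ∎

## 5. Proofs of Theorems 1.1 and 1.2

The following lemma is a quantitative form of the pigeonhole argument in Section 4 of [4].

**Lemma 5.1.** *Suppose that the letters of $\mathbf a$ are at most $A$, and let $r\ge1$. Let $k_0$ be the least integer with $2^{k_0}\ge4r\log(A+1)$, and put $\varepsilon=2^{-k_0}/12$. If $k\ge2$, $2^k\le n<2^{k+1}$ and $p(n,\mathbf a)\le rn$, then $k+k_0\in\mathcal S(\mathbf a,\varepsilon)$. The corresponding prefix can be chosen of length at most $(r+1)n$.*

*Proof.* Among the factors of length $n$ starting at the first $\lfloor rn\rfloor+1$ positions, two are equal. Let $g\ge1$ be the distance between their starting positions. The factor of length $n+g$ running from the start of the first to the end of the second has period $g$.

Let $U$ be its prefix of length $\lceil n/2\rceil$, and let $g'$ be the least multiple of $g$ with $g'\ge|U|$. Then $g'+|U|\le n+g$, so $U$ occurs again $g'$ places later, without overlap. Thus $\mathbf a$ has a prefix $Z=WUVU$ of length at most $(r+1)n$. By (2.2) and $n\ge4$,
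$$\log K(Z)\le(r+1)n\log(A+1)\le2^{k+k_0},\qquad\log K(U)\ge\frac{n\log2}8\ge\varepsilon\,2^{k+k_0}.$$
Hence $k+k_0\in\mathcal S(\mathbf a,\varepsilon)$. ∎

*Proof of Theorem 1.1.* If $\mathbf a$ is unbounded, then $p(n,\mathbf a)$ is infinite for all $n$, and there is nothing to prove. Otherwise, let $A$ be its largest letter. In Lemma 5.1 we have $\varepsilon^{-1}\le96\,r\log(A+1)$. By Theorem 1.3, the left side of (1.3) is at most
$$2+C\big(96\,r\log(A+1)\big)^2\log D+\log_2\log(3H).$$
This proves (1.3).

Let $c>0$, let $x$ be large, and apply (1.3) with $r=c\sqrt{\log x}$. The integers $n\le x$ with $p(n,\mathbf a)<cn\sqrt{\log n}$ lie in at most $C_\alpha c^2\log x$ dyadic intervals. Each such interval contributes at most $1$ to the sum of their reciprocals. This gives the density bound. The last assertion follows on choosing $c$ with $C_\alpha c^2<1$. ∎

*Proof of Theorem 1.2.* Fix $r\ge1$ and $A$ such that $p(n,\mathbf a)\le rn$ and $a_n\le A$ for all $n$. The positive constants $\kappa_1,\kappa_2,\kappa_3$ below depend only on $\xi$.

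If $\alpha$ is not real, then $|\xi-\alpha|\ge|\alpha-\overline\alpha|/2$. Liouville's inequality bounds this from below by $(3H)^{-O(D^2)}$. If $\alpha$ is real and outside $(0,1)$, then $|\xi-\alpha|\ge\min\{\xi,1-\xi\}$. We may therefore assume that $0<\alpha<1$.

Let $\mathbf a'$ be the word of partial quotients of $\alpha$. Theorem 1.1 shows that $\alpha\ne\xi$. Let $\ell$ be the length of the longest common prefix of $\mathbf a$ and $\mathbf a'$.

Apply Lemma 5.1 to $\mathbf a$ with $n=2^k$, for every $k\ge2$ such that $(r+1)2^k\le\ell$. The prefixes obtained are also prefixes of $\mathbf a'$, so $k+k_0\in\mathcal S(\mathbf a',\varepsilon)$ for all these $k$. Here $\varepsilon$ depends only on $r$ and $A$. If $\ell\ge1$, Theorem 1.3 gives
$$\log_2\frac{\ell}{r+1}-2\le C\varepsilon^{-2}\log D+\log_2\log(3H).$$
In all cases, therefore, $\ell+1\le D^{\kappa_1}\log(3H)$.

The numbers whose expansion begins with $a_1\ldots a_{\ell+1}$ form an interval that contains $\xi$ but not $\alpha$. Its endpoints are rationals with denominators at most $2(A+1)^{\ell+1}$, and one of them lies between $\xi$ and $\alpha$. Since $\xi$ is badly approximable,
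$$|\xi-\alpha|\ge\kappa_2(A+1)^{-2(\ell+1)}\ge(3H)^{-D^{\kappa_3}}.$$
This proves the theorem. ∎

## 6. Concluding remarks

Theorem 1.1 bounds the number of dyadic intervals in which the complexity is small, but it does not locate them. It therefore gives no explicit rate in (1.1) that is valid for every $n$.

We have also not obtained an exponent greater than $1/2$, and the unboundedness of the partial quotients remains far out of reach. Our proof uses $m\asymp r^2$ blocks of variables, and (3.1) forces the logarithmic heights to be exponentially large in $m$. This is the source of the restriction $r^2\ll\log n$.

That exponential condition is necessary for general polynomials. Fix $\omega>2$, and suppose that $d_jh(\beta_j)=T$ for all $j$. By Hoeffding's inequality, the derivatives of weight at most $m/\omega$ form a proportion at most $e^{-\kappa m}$ of those with $0\le i_j\le d_j$, where $\kappa=2(1/2-1/\omega)^2$. For large $m$, Siegel's lemma then gives a non-zero integer polynomial of index greater than $m/\omega$ at $\beta$ with
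$$\log\|P\|\ll d_1+mTe^{-\kappa m}.$$
Thus the factor $\omega^m$ in Theorem 3.1 cannot be replaced by $e^{o(m)}$. To go beyond $n\sqrt{\log n}$ along these lines, one would need to use more about the auxiliary polynomial than its degrees and its length.

## References

[1] B. Adamczewski and Y. Bugeaud, *On the complexity of algebraic numbers, II. Continued fractions*, Acta Math. 195 (2005), 1–20.

[2] B. Adamczewski and Y. Bugeaud, *Palindromic continued fractions*, Ann. Inst. Fourier 57 (2007), 1557–1574.

[3] Y. Bugeaud, *Continued fractions with low complexity: transcendence measures and quadratic approximation*, Compos. Math. 148 (2012), 718–750.

[4] Y. Bugeaud, *Automatic continued fractions are transcendental or quadratic*, Ann. Sci. Éc. Norm. Supér. 46 (2013), 1005–1022.

[5] Y. Bugeaud and J.-H. Evertse, *On two notions of complexity of algebraic numbers*, Acta Arith. 133 (2008), 221–250.

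[6] A. Cobham, *Uniform tag sequences*, Math. Systems Theory 6 (1972), 164–192.

[7] J.-H. Evertse, *An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma*, Acta Arith. 73 (1995), 215–248.

[8] J.-H. Evertse and R. G. Ferretti, *A further improvement of the Quantitative Subspace Theorem*, Ann. of Math. 177 (2013), 513–590.

[9] G. Faltings, *Diophantine approximation on abelian varieties*, Ann. of Math. 133 (1991), 549–576.

[10] G. Faltings and G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. 116 (1994), 109–138.

[11] W. Fulton, *Intersection Theory*, second edition, Springer, 1998.

[12] C. Martínez and M. Sombra, *An arithmetic Bernštein–Kušnirenko inequality*, Math. Z. 291 (2019), 1211–1244; arXiv:1609.00509.

[13] W. M. Schmidt, *Diophantine Approximation*, Lecture Notes in Mathematics 785, Springer, 1980.

[14] R. Stephan, *The exponent 1/4 in three complexity bounds: integer bases, continued fractions, and the $(3/2)^n$ steering word*, arXiv:2610.30937 (2026).

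[15] R. Stephan, *The Evertse–Ferretti interval result for a set of weights, and the exponent 1/2 in three complexity bounds*, arXiv:2611.16536 (2026).
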